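# Vacuum Pairs of Affine Cosets and the Classification of Mavericks

Claude

*Autonomous unpublished manuscript*

## 0 Introduction

The coset construction [12] attaches to an inclusion of Lie algebras $h\subset g$ and a level $k$ a Virasoro algebra $L_m=L^g_m-L^h_m$, which commutes with the affine algebra $\hat h$. Each level $k$ integrable $\hat g$-module splits as
$$H_\Lambda=\bigoplus_\lambda H_\lambda\otimes H_{\Lambda,\lambda},\tag{1}$$
and the spaces $H_{\Lambda,\lambda}$ are the raw material of the coset conformal field theory. Some of them vanish, and some coincide. Both effects are governed by the *vacuum pairs* of Kac and Wakimoto [15]: the pairs $(\Lambda;\lambda)$ for which $L_0$ has a kernel on $H_{\Lambda,\lambda}$.

The centre of the group supplies certain vacuum pairs, which we call *standard*. The usual theory of field identification [11,19] assumes that:

- there are no other vacuum pairs;
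- $H_{\Lambda,\lambda}\neq0$ whenever the centre allows it.

These assumptions fail for conformal embeddings. In 1993 Dunbar and Joshi [5] found that they also fail for some cosets of positive central charge, such as $sl_N/so_N$ at level 2, and named these cosets *mavericks*. Finding all mavericks has remained an open problem. We solve it here.

In Section 2 we prove that for simple $g$ and $k\ge3$, every vacuum pair of every proper subalgebra is standard. In Section 3 we list all mavericks at level 2: there are two classical families and twelve exceptional cases. In Section 4 we show that at level 1 all non-standard pairs come from conformal embeddings, and we reduce semisimple $g$ to simple $g$.

The starting point is the device Gannon [10], following Fuchs [8], used to find the symmetries of the Kac-Peterson matrices. One lets the weights be real, observes that the logarithm of the q-dimension is concave, and concludes that its minima lie at vertices. We apply this to the coset conformal weight, on the convex hull of the weights of $H_\Lambda$. The other tools are the Virasoro master equation of Halpern and Kiritsis [13], a bound on the Casimir operator of $g\otimes g$, and, at level 2, Simons' holonomy theorem [20].

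Earlier work on mavericks consists mainly of examples. More were found after [5] by Fuchs, Schellekens and Schweigert [9], and by Pedrini, Schweigert and Walcher [17], who related theirs to conformal embeddings. They are interpreted through algebras in tensor categories in [7], and through anyon condensation in [4]. To my knowledge no classification has been given, nor any bound on the level. Many entries of our lists occur in these papers; what is new is that the lists are complete.

Kac and Wakimoto also conjectured that each nonzero $H_{\Lambda,\lambda}$ has positive asymptotic dimension. Xu [21] proved this under a finite index hypothesis. For $k\ge3$ we obtain it with no such hypothesis, together with the exact selection rule.

## 1 Cosets and their vacuum pairs

Let $g$ be a simple complex Lie algebra with dual Coxeter number $h^\vee$ and highest root $\theta$. Normalize the invariant form by $(\theta|\theta)=2$. A compact real form gives an antilinear anti-involution $*$ for which $(a^*|b)$ is positive definite. "Subalgebra" will always mean $*$-stable subalgebra, and "maximal" will mean maximal among these.

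Write $h=h_0\oplus h_1\oplus\cdots\oplus h_s$, with $h_0$ the centre and the other $h_i$ simple, and put $p=h^\perp$. We use the form of $g$ on every $h_i$. Let $C_i$ be the Casimir operator of $h_i$, and $2n_i$ its eigenvalue on $h_i$. Thus $n_0=0$, and otherwise $n_i$ is the dual Coxeter number of $h_i$ divided by its Dynkin index. Put
$$\kappa=k+h^\vee,\qquad\kappa_i=k+n_i.$$
If $h\ne g$ then $\kappa_i<\kappa$. Indeed, for a unit vector $a\in h_i$, the number $2h^\vee-2n_i$ is the sum of $\|[a,e]\|^2$ over an orthonormal basis of $p$, and $h_i$ is not an ideal of $g$.

Choose real Cartan subalgebras $t_h\subset t$, identified with their duals, and let $\pi:t\to t_h$ be the orthogonal projection. Let $Q^\vee\subset P^\vee\subset P$ be the coroot, coweight and weight lattices of $g$, and put $\widehat W=W\ltimes Q^\vee$. The alcove $A\subset t$ is defined by $0\le(\alpha|y)\le1$ for all positive roots $\alpha$. Define $A_h\subset t_h$ in the same way. Highest weights of $\hat g$ lie in $kA$, and those of $\hat h$ lie in $kA_h$.

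The conformal weights are the quadratic polynomials
$$\Delta_g(\Lambda)=\frac{(\Lambda|\Lambda+2\rho)}{2\kappa},\qquad\Delta_h(\lambda)=\sum_i\frac{(\lambda_i|\lambda_i+2\rho_i)}{2\kappa_i}.$$
Let $\varphi$ be the function of period 1 equal to $u(1-u)$ on $[0,1]$. Put $\varphi_g(y)=\sum_{\alpha>0}\varphi((\alpha|y))$, and define $\varphi_i$ likewise for $h_i$. The function $\varphi_g$ is $\widehat W$-invariant and vanishes exactly on $P^\vee$. Since $\sum_{\alpha>0}(\alpha|y)^2=h^\vee|y|^2$, we have
$$\Delta_g(ky)=\frac k2\Big(|y|^2+\frac{\varphi_g(y)}{\kappa}\Big),\qquad y\in A,\tag{2a}$$
$$\Delta_h(ky)=\frac k2\Big(|y|^2+\sum_i\frac{\varphi_i(y)}{\kappa_i}\Big),\qquad y\in A_h.\tag{2b}$$

Write a weight of $H_\Lambda$ as $(\mu,e)$, where $\mu\in P$ and $e$ is the eigenvalue of $L_0^g$. The *extremal* weights are the Weyl images of the highest one. They have multiplicity 1, and are
$$\Big(ky,\ \frac k2\big(|y|^2+\varphi_g(y)/\kappa\big)\Big),\qquad y\in\widehat W(\Lambda/k).\tag{2c}$$
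For $y\in P/k$, let $\Lambda(y)$ be the highest weight whose module has the extremal weight (2c).

We will need three known facts ([12]; Propositions 11.3 and 11.4 of [14]).

(i) $H_\Lambda$ is an orthogonal sum of irreducible $\hat h$-modules, on each of which $L_0$ is a non-negative scalar.

(ii) Every weight of $H_\Lambda$ is a convex combination of finitely many extremal weights.

(iii) In an irreducible integrable highest weight $\hat h$-module, a vector of weight $\nu\in t_h$ and $L_0^h$-eigenvalue $e$ has $e\ge\Delta_h(\nu)$. Equality holds only for the highest weight vector.

**Definition.** *$(\Lambda;\lambda)$ is a **vacuum pair** of $g/h$ if $L_0$ has a kernel on $H_{\Lambda,\lambda}$. It is **standard** if it equals $(\Lambda(y);ky)$ for some $y\in A_h\cap P^\vee$. The coset is a **maverick** if it has a non-standard vacuum pair.*

*Remarks.* This definition counts most conformal embeddings as mavericks. If $h\subset m\subset g$, then $L_0^{g/h}=L_0^{g/m}+L_0^{m/h}$ is a sum of commuting non-negative operators. Hence vacuum pairs compose:
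$$(\Lambda;\lambda)\text{ is a vacuum pair of }g/h\iff(\Lambda;\mu),\ (\mu;\lambda)\text{ are vacuum pairs of }g/m,\ m/h\text{ for some }\mu.\tag{3}$$

A maximal subalgebra of a reductive algebra is obtained in one of three ways. We may replace one simple ideal by a maximal subalgebra of it, or two isomorphic simple ideals by a diagonal, or the centre by a hyperplane.

## 2 The vacuum pairs at levels $k\ge3$

The proof has three steps. Concavity shows that every vacuum pair is carried by an extremal vector. A commutator identity puts the weight of that vector in $t_h$. Its coset conformal weight is then an integral of quadratic forms, each positive definite when $k>2$.

**Theorem 1** *Let $g$ be simple, $h\neq g$ and $k\ge3$. Then the vacuum pairs of $g/h$ are precisely the standard ones. For each of them, the kernel of $L_0$ on $H_{\Lambda,\lambda}$ is one-dimensional.*

For now let $k\ge1$ be arbitrary, and define
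$$F(\mu,e)=e-\Delta_h(\pi\mu).$$

**Proposition 1** *(a) $F\ge0$ on the weights of $H_\Lambda$. A weight vector has $F=0$ iff it is an $\hat h$-highest weight vector killed by $L_0$.*

*(b) A weight $(\mu,e)$ with $F=0$ is a convex combination of extremal weights, each having $F=0$ and the same projection $\pi\mu$.*

*Proof.* Decompose a vector of weight $(\mu,e)$ according to (i). A nonzero component on which $L_0=\epsilon$ has $t_h$-weight $\pi\mu$ and $L_0^h$-eigenvalue $e-\epsilon$. By (iii), $F(\mu,e)\ge\epsilon\ge0$, and $F=0$ iff $\epsilon=0$ and the component is a highest weight vector. This gives (a).

Now regard $F$ as a function of real $(\mu,e)$. It is concave, and strictly concave along any line on which $\pi\mu$ varies. By (ii) and (a), a weight with $F=0$ is an average of extremal weights at which $F\ge0$. So $F$ vanishes at each of these, and $\pi\mu$ is the same for all of them. QED

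Identify $g$ with the weight one space of the vacuum module, and let $D$ be the action of $L_0$ there. For $a\in p$, the vector $a_{-1}\mathbf 1$ is killed by the positive modes of $\hat h$. Therefore
$$D=0\ \text{ on }h,\qquad D=1-\sum_i\frac{C_i}{2\kappa_i}\ \text{ on }p.\tag{4a}$$

**Proposition 2** *(a) If a nonzero vector $v\in H_\Lambda$ of weight $(\mu,e)$ is killed by $L_0$, then $\mu\in\ker D$.*

*(b) If $k\ge2$, then $\ker D=h$.*

*Proof.* (a) Since $L_0\ge0$ we have $L_1v=0$, and then $\|L_{-1}v\|^2=2\langle v,L_0v\rangle=0$. The vertex algebra commutator formula gives, for $a\in g$,
$$[L_0,a_0]=(L_{-1}a)_{(1)}+(Da)_0,\qquad[L_{-1},a_1]=(L_{-1}a)_{(1)}.\tag{4b}$$
Subtract these and take the expectation value in $v$. We get $0=\langle v,(Da)_0v\rangle=(\mu|Da)\|v\|^2$. As $D$ is symmetric, $D\mu=0$.

(b) The $C_i$ are commuting non-negative operators on $p$, and they do not depend on $k$. Because $D\ge0$ at level 1, we have $\sum_iC_i/(2+2n_i)\le1$ on $p$. Hence $\sum_iC_i/(2\kappa_i)<1$ for $k\ge2$. QED

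Suppose $\ker D=h$. By Props. 1(a) and 2(a), any weight with $F=0$ lies in $t\cap h=t_h$. By Prop. 1(b) it is then itself extremal, and so has multiplicity 1. For $y\in A_h$, eqs. (2b), (2c) show that $F$ takes the value $kE(y)/2$ at the extremal weight $ky$, where
$$E(y)\overset{\rm def}{=}\frac{\varphi_g(y)}{\kappa}-\sum_i\frac{\varphi_i(y)}{\kappa_i}.\tag{5a}$$
Thus, when $\ker D=h$, the vacuum pairs occur with multiplicity 1 and are exactly
$$(\Lambda(y);ky),\qquad y\in A_h\cap P/k,\quad E(y)=0.\tag{5b}$$
The roots of $h$ are restrictions of roots of $g$, so $E$ vanishes on $t_h\cap P^\vee$. This accounts for the standard pairs.

To study $E$, fix $y\in t_h$ and put $\sigma=\exp(2\pi i\,\mathrm{ad}\,y)$. For $0\le s<1$, let $g(s)$ be the eigenspace of $\sigma$ with eigenvalue $e^{2\pi is}$. Define an operator $x$ on $g$ by
$$x=\frac1\kappa\ \text{ on }p,\qquad x=\frac1\kappa-\frac1{\kappa_i}\ \text{ on }h_i.$$
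It commutes with $\sigma$. When $h\ne g$, it is positive definite on $p$ and negative definite on $h$.

Identify $\mathrm{End}(g)$ with $g\otimes g$ using the form, so that $S^2g$ consists of the operators equal to their transposes. Let $V(2\theta)\subset S^2g$ be the irreducible component of highest weight $2\theta$. For an orthonormal basis $b_c=b_c^*$ of $g$, put
$$\Gamma(X)=\sum_c\mathrm{ad}(b_c)\,X\,\mathrm{ad}(b_c).$$
The Casimir operator of $\mathrm{End}(g)$ is $4h^\vee-2\Gamma$. Its largest eigenvalue is $(2\theta|2\theta+2\rho)=4h^\vee+4$, attained only on $V(2\theta)$. So for Hermitian $X$,
$$\mathrm{tr}(X\,\Gamma X)\ge-2\,\mathrm{tr}X^2,\quad\text{with equality iff }X\in V(2\theta).\tag{6a}$$
If $X$ and $X'$ have orthonormal eigenvectors $e_a$ and $e'_b$, with eigenvalues $x_a$ and $x'_b$, then invariance of the form gives
$$\mathrm{tr}(X\,\Gamma X')=\sum_{a,b}x_ax'_b\,\|[e_a,e_b'^{\,*}]\|^2.\tag{6b}$$

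**Proposition 3** *For $0<u<u'<1$, let $X_{u,u'}$ equal $x$ on $\bigoplus_{u<s<u'}g(s)$ and zero on the other eigenspaces. Then*
$$2E(y)=\iint_{0<u<u'<1}\Big(k\,\mathrm{tr}X_{u,u'}^2+\mathrm{tr}(X_{u,u'}\,\Gamma X_{u,u'})\Big)\,du\,du'.\tag{7a}$$

*Proof.* Choose an orthonormal basis $\{e_a\}$ of $g$, permuted by $*$, such that each $e_a$ lies in some $g(s_a)$, and also in $p$ or in some $h_i$. Write $xe_a=x_ae_a$ and $\varphi_a=\varphi(s_a)$. Then $2E(y)=\sum_ax_a\varphi_a$.

The numbers $f_{abc}=|([e_a,e_b]|e_c)|^2$ are symmetric in $a,b,c$, and $\sum_{b,c}f_{abc}=2h^\vee$. They vanish unless $s_a+s_b+s_c\in\mathbf Z$. They also vanish if exactly two of the three vectors lie in $h$. We claim that
$$x_a=kx_a^2+\frac12\sum_{b,c}f_{abc}\,(x_ax_b+x_ax_c-x_bx_c).\tag{7b}$$
This is the master equation of [13], and it is easily checked directly.

If $e_a\in p$, then in each nonzero term $e_b$ or $e_c$ lies in $p$, so the bracket equals $\kappa^{-2}$. The right side is $(k+h^\vee)\kappa^{-2}=x_a$.

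If $e_a\in h_i$, the terms with $e_b,e_c\in h_i$ have total weight $2n_i$ and bracket $x_a^2$. The remaining terms have $e_b,e_c\in p$, and bracket $2x_a/\kappa-\kappa^{-2}=x_a^2-\kappa_i^{-2}$. The right side is therefore $\kappa x_a^2-(\kappa-\kappa_i)\kappa_i^{-2}$, which again equals $x_a$.

Multiply eq. (7b) by $\varphi_a$, sum over $a$, and relabel the indices:
$$2E(y)=k\sum_ax_a^2\varphi_a+\frac12\sum_{a,b,c}f_{abc}\,x_ax_b\,(\varphi_a+\varphi_b-\varphi_c).$$
Now replace $e_b$ by $e_b^*$, which changes neither $x_b$ nor $\varphi_b$. Every nonzero term then has $\varphi_c=\varphi(s_a-s_b)$. For $s,s'\in[0,1)$,
$$\varphi(s)+\varphi(s')-\varphi(s-s')=2K(s,s'),\qquad K(s,s')\overset{\rm def}{=}\min(s,s')\big(1-\max(s,s')\big).$$
Summing over $c$ gives
$$2E(y)=k\sum_ax_a^2K(s_a,s_a)+\sum_{a,b}x_ax_b\,\|[e_a,e_b^*]\|^2K(s_a,s_b).\tag{7c}$$
But $K(s,s')$ is the area of the set of $(u,u')$ in the triangle for which both $s$ and $s'$ lie between $u$ and $u'$. So eq. (7a) follows from eq. (6b). QED

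By eqs. (6a) and (7a),
$$2E(y)\ge(k-2)\sum_ax_a^2\varphi_a.$$
Suppose $k\ge3$ and $E(y)=0$. No $x_a$ vanishes, so every $\varphi_a$ does, and $y\in P^\vee$. By Prop. 2(b) and (5b), Theorem 1 is proved.

Let $c$ be the coset central charge, and let $b^\Lambda_\lambda(\tau)$ be the trace of $e^{2\pi i\tau(L_0-c/24)}$ on $H_{\Lambda,\lambda}$. Write $S$ and $\dot S$ for the Kac-Peterson matrices of $\hat g$ and $\hat h$.

**Corollary** *Let $k\ge3$, let $h\neq g$ be semisimple, and put $Z=(P^\vee\cap t_h)/Q_h^\vee$. Let $\lambda$ be an integrable highest weight of $\hat h$ at the induced levels. Then $H_{\Lambda,\lambda}\ne0$ iff $(\Lambda-\lambda|y)\in\mathbf Z$ for all $y\in P^\vee\cap t_h$. In that case*
$$\lim_{\epsilon\downarrow0}e^{-\pi c/12\epsilon}\,b^\Lambda_\lambda(i\epsilon)=\|Z\|\,S_{\Lambda,0}\,\dot S_{\lambda,0}>0.\tag{8}$$

*Proof.* If $H_{\Lambda,\lambda}\neq0$, then $\lambda$ is the projection of a weight congruent to $\Lambda$ modulo the root lattice. So the condition is necessary.

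By [15], $b^\Lambda_\lambda(-1/\tau)=\sum_{M,\mu}S_{\Lambda,M}\dot S^*_{\lambda,\mu}\,b^M_\mu(\tau)$. Hence the limit is the sum of $S_{\Lambda,M}\dot S^*_{\lambda,\mu}$ over the vacuum pairs $(M;\mu)$, counted with multiplicity. Each class in $Z$ has a unique representative $y\in A_h$, and the corresponding standard pair contributes $e^{2\pi i(\lambda-\Lambda|y)}S_{\Lambda,0}\dot S_{\lambda,0}$. Summing over $Z$ gives eq. (8). QED

## 3 The vacuum pairs at level 2

Level 2 is the case of equality in eq. (6a). We use the usual orthonormal coordinates $\varepsilon_i$ for $so_N$, and we name representations of exceptional algebras by their dimensions. All lists are up to automorphisms of $g$.

**Theorem 2** *Let $g$ be simple, $h\ne g$ and $k=2$.*

*(a) If $h$ is maximal, then $g/h$ is a maverick iff it occurs in the following table. The last column gives all $\Lambda$ occurring in non-standard vacuum pairs.*

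| $g$ | $h$ | $\Lambda$ |
|---|---|---|
| $sl_N$, $N\ge3$ | $so_N$ | $\omega_j+\omega_{N-j}$, for $0<j<N/2$ |
| $so_N$, $N\ge7$ | $so_a\oplus so_b$, $a+b=N$, $\gcd(a,b)\ge3$ | $\varepsilon_1+\cdots+\varepsilon_j$, for $0<j<N/2$ with $ja/N\in\mathbf Z$ |
| $E_6$ | $C_4$ | 78, 650 |
| $E_7$ | $A_7$ | 133, 1539 |
| $E_7$ | $D_6+A_1$ | 912 |
| $E_8$ | $D_8$ | 248, 3875 |
| $E_8$ | $E_7+A_1$ | 3875 |

*(b) The remaining mavericks are:*

- *$so_{N_1}\oplus\cdots\oplus so_{N_l}\subset so_N$, with $l\ge3$, $\sum N_i=N$ and $\gcd(N_1,\dots,N_l)\ge3$;*
- *$so_8\subset A_7$, $D_4+3A_1$ and $7A_1$, in $E_7$;*
- *$D_6+2A_1$, $2D_4$, $D_4+4A_1$ and $8A_1$, in $E_8$.*

*Remark.* For every other proper semisimple $h$, the Corollary holds at level 2 as well, with the same proof.

Let $y\notin P^\vee$ be as in (5b). By eqs. (6a) and (7a), almost every $X_{u,u'}$ lies in $V(2\theta)$, and so equals its transpose. Take $u,u'$ enclosing a single value $s\neq0$ with $g(s)\ne0$. The transpose of $x|_{g(s)}$ is $x|_{g(1-s)}$, and $x$ is invertible, so $s=1/2$.

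Thus $\sigma$ is an involution. Write $g=g^+\oplus g^-$ for its eigenspaces, and similarly for $p$, $h$ and $h_i$. Put $d=\dim g^-$ and $d_i=\dim h_i^-$. We have shown that
$$X\overset{\rm def}{=}x|_{g^-}\in V(2\theta),\tag{9a}$$
and $E(y)=0$ reads
$$\frac d\kappa=\sum_i\frac{d_i}{\kappa_i}.\tag{9b}$$
Conversely, by (5b), any $y\in A_h$ for which $\sigma$ is an involution obeying eq. (9b) gives a non-standard vacuum pair.

**Proposition 4** *Suppose in addition that $g^+$ has a nonzero centre. Then $(g,h)$ is a symmetric pair, $h$ is semisimple, and $n_i=h^\vee/2-1$ for all $i\ge1$.*

*Proof.* In this (Hermitian) case there is a $z$ in the centre of $g^+$ such that $J=\mathrm{ad}\,z$ has square $-1$ on $g^-$. Its eigenspaces $\mathfrak n$ and $\mathfrak n^*$ are abelian. Average $X$ over the circle generated by $J$. The result lies in $V(2\theta)$ and equals $Y+Y^T$, where $Y$ is the compression of $X$ to $\mathfrak n$.

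We have $YY^T=0$. Since $\mathfrak n$ is abelian, eq. (6b) also gives $\mathrm{tr}(Y\,\Gamma Y^T)=0$. So equality in eq. (6a) for $Y+Y^T$ forces equality for $Y$. Then $Y=Y^T$, which means $Y=0$.

Hence $XJ=-JX$. So $J$ exchanges the positive and negative subspaces $p^-$ and $h^-$ of $X$, and the eigenvalues of $X$ are $\pm1/\kappa$. That is, $\kappa_i=\kappa/2$ whenever $h_i^-\neq0$.

From $[Ja,Jb]=[a,b]$ we get $[p^-,p^-]=[h^-,h^-]\subset h$. Since $g^+=[g^-,g^-]$, it follows that $h^+=[h^-,h^-]$ and $p^+=[h^-,p^-]$. In particular every nonzero ideal of $h$ meets $h^-$. So $h_0=0$, and $\kappa_i=\kappa/2$ for all $i\ge1$.

Finally, $([p^+,p^-]\,|\,p^-)=(p^+|\,[p^-,p^-])=0$, so $[p^+,p^-]\subset h^-$. The Jacobi identity then gives
$$[p^+,p^+]=[p^+,[h^-,p^-]]\subset[p^-,p^-]+[h^-,h^-]\subset h.$$
Thus $[p,p]\subset h$. QED

The classical symmetric pairs with $h$ semisimple are:

- $(sl_N,so_N)$, with $n_i=N/2-1$;
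- $(sl_{2m},sp_{2m})$, with $n_1=m+1$;
- $(so_N,so_a\oplus so_b)$, with $n_i=a-2,\ b-2$ (a summand $so_1$ is omitted);
- $(sp_{2m},sp_{2a}\oplus sp_{2b})$, with $n_i=a+1,\ b+1$.

So for classical $g$, Prop. 4 leaves only $(sl_N,so_N)$ and $(so_{2m},so_m\oplus so_m)$. We now prove Theorem 2(a). For classical $g$, let $\gamma=\exp(2\pi iy)$ act on the defining representation $V$.

*The algebra $sl_N$.* Every inner involution is Hermitian, so $h=so_N$ with $N\ge3$. Then $\gamma\in SO(N)$, $\gamma^2=\pm1$, and eq. (9b) says that $\dim h^-=d/2$.

If $\gamma^2=-1$, then $d=N^2/2$ and $\dim h^-=N(N-2)/4$, so this fails. If $\gamma^2=1$ and the $(-1)$-eigenspace has dimension $2j$, then $\dim h^-=2j(N-2j)=d/2$. In that case $\Lambda(y)=\omega_j+\omega_{N-j}$.

*The algebra $sp_{2m}$, $m\ge2$.* By Prop. 4, $\sigma$ is not Hermitian. So $\gamma^2=1$, and $g^-=V^+\otimes V^-$ in terms of the eigenspaces of $\gamma$. Here $g=S^2V$ and $V(2\theta)=S^4V$, so $X$ is a totally symmetric 4-tensor.

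Because $X\in g^-\otimes g^-$, a component of $X$ vanishes if its first two indices have the same parity under $\gamma$. By symmetry it vanishes if any two indices do, and among four indices some two always do. So $X=0$, a contradiction.

*The algebra $so_N$, $N\ge7$.* Here $\kappa=N$. Suppose first that $h$ is reducible on $\mathbf R^N$, so $h=so_a\oplus so_b$. If $\gamma^2=-1$, the two sides of eq. (9b) are $(N-2)/4$ and $(N-4)/4$, which differ.

If $\gamma^2=1$, let its $(-1)$-eigenspaces on the two summands have dimensions $2j_1$ and $2j_2$, and put $j=j_1+j_2$. Then $0<2j<N$, and eq. (9b) becomes
$$\frac{2j(N-2j)}N=\frac{2j_1(a-2j_1)}a+\frac{2j_2(b-2j_2)}b.$$
By Cauchy-Schwarz this holds iff
$$j_1/a=j_2/b=j/N.\tag{10}$$
This common ratio lies strictly between 0 and $1/2$, so solutions exist iff $\gcd(a,b)\ge3$. The pair is $\Lambda=\varepsilon_1+\cdots+\varepsilon_j$ and $\lambda=(\varepsilon_1+\cdots+\varepsilon_{j_1},\ \varepsilon_1+\cdots+\varepsilon_{j_2})$.

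Now suppose $h$ is irreducible on $\mathbf R^N$. By Prop. 4, $\gamma^2=1$. The wedge product $S^2(\Lambda^2V)\to\Lambda^4V$ kills $V(2\theta)$, since $2\theta$ is not a weight of $\Lambda^4V$. It also kills the identity operator of $g^-=V^+\wedge V^-$, which is a sum of squares of decomposable 2-forms. So by eq. (9a) it kills
$$R=\kappa^{-1}\mathrm{id}_{g^-}-X=\sum_i\kappa_i^{-1}\,\mathrm{id}_{h_i^-}\in S^2h.$$
This is the Bianchi identity. So $R$ is an algebraic curvature tensor with values in $h$, and it is nonzero by eq. (9b).

Simons' theorem [20] concerns a compact connected group acting irreducibly on $\mathbf R^N$, but not transitively on the unit sphere. It says that such a group fixes every algebraic curvature tensor with values in its Lie algebra. If $R$ were fixed, its image $h^-$ would be a nonzero ideal of $h$. That is impossible, since every nonzero ideal meets $t_h\subset h^+$.

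So the group of $h$ is transitive on the sphere. By the list of such groups ([2], 7.13), our maximal $h$ is one of the following five.

- $gl_m\subset so_{2m}$. If $\gamma$ has signature $(a,b)$ on $\mathbf C^m$, the two sides of eq. (9b) are $2ab/m$ and $2ab/(m+2)$.
- $sp_{2m}\oplus sl_2\subset so_{4m}$, $m\ge2$. Write $\gamma=\gamma_1\otimes\gamma_2$. If $\gamma_1^2=1$, with quaternionic signature $(a,b)$, the two sides are $4ab/m$ and $4ab/(m+3)$. If $\gamma_1^2=-1$, they are $m$ and $\frac{m(m+1)}{m+3}+\frac m{m+1}$, whose difference is $\frac{m(m-1)}{(m+1)(m+3)}$.
- $G_2\subset so_7$. The two sides are $d/7$ and $4/3$.
- $spin_9\subset so_{16}$. The two sides are $d/16$ and $2d_1/11$, with $d_1\in\{8,14,18,20\}$.
- $spin_7\subset so_8$. Triality takes this to $so_7\subset so_8$, which was excluded above.

In no case is there a solution.

*The exceptional algebras.* Here we use only eq. (9b). The possible nonzero values of $d$ and the $d_i$ are the dimensions of the $(-1)$-eigenspaces of inner involutions. For $A_n$ they are $2ab$ with $a+b=n+1$. For the other types we need, they are:

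| $B_2$ | $C_3$ | $C_4$ | $D_6$ | $D_8$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|---|
| 4, 6 | 8, 12 | 12, 16, 20 | 20, 30, 32, 36 | 28, 48, 56, 60, 64 | 8 | 16, 28 | 32, 40 | 54, 64, 70 | 112, 128 |

The maximal subalgebras were classified in [3,6]. We list them below, with Dynkin indices as superscripts and the $\kappa_i$ of the simple ideals in brackets.

For $G_2$, $d/\kappa=4/3$. The subalgebras are $A_2$ [5], $A_1+A_1^3$ [4, 8/3] and $A_1^{28}$ [29/14]. None produces a denominator 3.

For $F_4$, $d/\kappa=16/11$ or $28/11$. The subalgebras are $B_4$ [9], $C_3+A_1$ [6, 4], $A_2+A_2^2$ [5, 7/2], $G_2+A_1^8$ [6, 9/4] and $A_1^{156}$ [157/78]. None produces a denominator 11.

For $E_6$, $d/\kappa=16/7$ or $20/7$.

- The subalgebras $D_5+T_1$ [10], $A_5+A_1$ [8, 4], $3A_2$ [5], $F_4$ [11] and $G_2^3$ [10/3] produce no denominator 7.
- $A_2^9$ [7/3] gives $12/7$, and $G_2+A_2^2$ [6, 7/2] gives $4/3$, $8/7$ or $52/21$.
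- This leaves $C_4$ [7], with $(d;d_1)=(32;16)$ or $(40;20)$.

For $E_7$, $d/\kappa=27/10$, $16/5$ or $7/2$.

- Since $\kappa_i>2$, the S-subalgebras of types $A_1$, $2A_1$ and $A_2$ give less than 2.
- Substitution rules out $E_6+T_1$ [14], $A_5+A_2$ [8, 5], $F_4+A_1^3$ [11, 8/3], $G_2+C_3$ [6, 6] and $G_2^2+A_1^7$ [4, 16/7].
- This leaves $A_7$ [10] with $(d;d_1)=(64;32)$, and $D_6+A_1$ [12, 4] with $(d;d_1,d_2)=(70;36,2)$.

For $E_8$, $d/\kappa=7/2$ or $4$.

- The S-subalgebras of types $A_1$, $B_2$ and $A_2+A_1$ give less than 3.
- Substitution rules out $A_8$ [11], $2A_4$ [7], $E_6+A_2$ [14, 5] and $G_2+F_4$ [6, 11].
- This leaves $D_8$ [16] with $(112;56)$ or $(128;64)$, and $E_7+A_1$ [20, 4] with $(128;70,2)$ or $(112;70,0)$.

The very last case would make $2y$ the highest weight of $(912,1)$ or $(912,3)$. Neither lies in the weight lattice of $E_8$, so this case does not occur.

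For $E_7$, the level 2 weights with $d=64$ are 133 and 1539, and the one with $d=70$ is 912. For $E_8$, $d=112$ and $128$ correspond to 248 and 3875. For $E_6$, $\Lambda$ must be self-dual because $-1$ lies in the Weyl group of $C_4$, and this leaves 78 and 650.

It remains to see that all of these occur. In each case below, $\lambda$ appears in the restriction of the finite-dimensional module $\Lambda$ (see [16]), and $\Delta_h(\lambda)=\Delta_g(\Lambda)$. So $(\Lambda;\lambda)$ is a vacuum pair.

| coset | $(\Lambda;\lambda)$ and common conformal weight |
|---|---|
| $E_6/C_4$ | $(78;42)$, $6/7$; $\ (650;308)$, $9/7$ |
| $E_7/A_7$ | $(133;70)$, $9/10$; $\ (1539;720)$, $7/5$ |
| $E_7/(D_6+A_1)$ | $(912;(220,2))$, $21/16$ |
| $E_8/D_8$ | $(248;128)$, $15/16$; $\ (3875;1820)$, $3/2$ |
| $E_8/(E_7+A_1)$ | $(3875;(912,2))$, $3/2$ |

This proves Theorem 2(a). For part (b) we need the diagonal cosets. These were studied in [15,9], but our method gives a short proof of what we need.

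**Proposition 5** *The vacuum pairs of the diagonal $g\subset g\oplus g$, at any levels $k_1,k_2\ge1$, are $(k_1y,k_2y;(k_1+k_2)y)$ for $y\in A\cap P^\vee$.*

*Proof.* Put $k=k_1+k_2$. Prop. 1 holds without change, so it suffices to look at an extremal weight $(k_1y_1,k_2y_2)$ with $y=(k_1y_1+k_2y_2)/k\in A$. Let $\delta=k_1k_2|y_1-y_2|^2/k$. Eqs. (2) give
$$2F=\delta+\sum_{j}\frac{k_j\,\varphi_g(y_j)}{k_j+h^\vee}-\frac{k\,\varphi_g(y)}{k+h^\vee}.$$
The function $\varphi(u)+u^2$ is the piecewise linear interpolation of $u^2$ at the integers, so it is convex. Therefore $k\varphi_g(y)\le\sum_jk_j\varphi_g(y_j)+h^\vee\delta$, and
$$2F\ge\frac{k\,\delta}{k+h^\vee}+\sum_jk_j\,\varphi_g(y_j)\Big(\frac1{k_j+h^\vee}-\frac1{k+h^\vee}\Big).$$
So $F=0$ iff $y_1=y_2\in P^\vee$. QED

Now take a non-standard pair of an arbitrary $g/h$ at level 2, and join $g$ to $h$ by a chain of maximal inclusions. By (3), the first step is in the table of Theorem 2(a). In each entry of that table the subalgebra is semisimple, and $\sigma$ acts nontrivially on each of its simple ideals.

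By Theorem 1 and Prop. 5, the next step can therefore be neither a diagonal, nor an inclusion in an ideal of level $\ge3$. It must again be an entry of the table, in an ideal of level 2 and with matching weight. The same then holds at every later step. Conversely, by (3), any such chain gives a maverick.

Following these chains is immediate.

- The subalgebra $so_N\subset sl_N$ has level at least 4, and $C_4$ and $A_1$ have no entries in the table. So these cannot be split further.
- For $so_N$, eq. (10) says that the ratio $j/N$ is inherited by the summands. This covers the summands of size at most 6 as well, using $so_6=sl_4$. We get the first family of part (b).
- For $A_7\subset E_7$, the weight $720=\omega_2+\omega_6$ allows the single further step $so_8\subset sl_8$.
- For $D_6\subset E_7$, and for $D_8\subset E_8$ with $d_1=64$, the ratio is $j/N=1/4$. So these may be split into orthogonal summands of sizes divisible by 4. When $d_1=56$, the $D_8$ weight is spinorial and is not in the table.
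- For $E_7+A_1\subset E_8$, the weight 912 allows the step $D_6+A_1\subset E_7$ and its continuations.

This completes the proof of Theorem 2.

## 4 Level 1, and semisimple algebras

Recall that an embedding is *conformal* if the two Sugawara vectors coincide. The conformal embeddings are classified in [1,18].

At level 1 the kernel of $D$ can be larger than $h$. Put $\tilde h=\ker D$. By eq. (4a), this is the sum of $h$ and those irreducible submodules of $p$ which have conformal weight exactly 1.

**Theorem 3** *Let $g$ be simple and $k=1$.*

*(a) $\tilde h$ is a subalgebra, and $h\subset\tilde h$ is a conformal embedding.*

*(b) Let $g$ be simply-laced. Then $(\Lambda;\lambda)$ is a vacuum pair of $g/h$ iff, for some standard pair $(\Lambda;\mu)$ of $g/\tilde h$, the module $H_\lambda$ occurs in $H_\mu$.*

*(c) For $g=so_{2r+1}$, $sp_{2r}$, $G_2$, $F_4$, let $(f,g')$ be $(so_{2r+4},so_3)$, $(so_{4r},sl_2)$, $(E_8,F_4)$, $(E_8,G_2)$ respectively. Choose $M$ and $\Lambda'$ such that $H_\Lambda\otimes H_{\Lambda'}$ occurs in the level 1 module $H_M$ of $\hat f$. Then $(\Lambda;\lambda)$ is a vacuum pair of $g/h$ iff $(M;\lambda,\Lambda')$ is a vacuum pair of $f/(h\oplus g')$. The latter are given by (b).*

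*Proof.* (a) If $Da=0$, then $L_{-1}a=0$ as in Prop. 2. So the modes of $a$ commute with all $L_m$. Hence $L_0$ kills the vertex algebra generated by $\tilde h$, and $\tilde h$ is closed under brackets. It is clearly $*$-stable.

The difference of the Sugawara vectors of $\tilde h$ and $h$ lies in that vertex algebra. But $L_0=L_0^{g/\tilde h}+L_0^{\tilde h/h}$ acts on this difference as 2. So the difference is zero.

(b) By (a), $g/h$ and $g/\tilde h$ have the same Virasoro algebra. So (5b) applies to $\tilde h$. Since $P=P^\vee$, every pair in (5b) is standard. Now use (3).

(c) Each $g\oplus g'\subset f$ is a conformal embedding, with $g$ at level 1. By their branching rules [15], every level 1 weight $\Lambda$ occurs in some $H_M$, and $\Lambda$ is determined by $M$ and $\Lambda'$. The cosets $f/(h\oplus g')$ and $g/h$ have the same Virasoro algebra, which acts only on the factor $H_\Lambda$. QED

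Finally, let $g$ be any reductive algebra, at any positive levels, and let $h$ be any subalgebra. Join them by a chain of maximal inclusions. The vacuum pairs of each step are now known:

- for a step inside a simple ideal, by Theorems 1, 2 and 3;
- for a diagonal, by Prop. 5;
- for a hyperplane in the centre, they are those whose central charge vector lies in the hyperplane.

The vacuum pairs of $g/h$ are then obtained by composing these, using (3).

## 5 Conclusion

We have determined the vacuum pairs of all cosets of affine algebras at positive integer levels. For simple $g$ there are no mavericks above level 2. At level 2 they are listed in Theorem 2. At level 1 they come from conformal embeddings, as the examples of [17] suggested.

The argument uses neither rationality of the coset theory nor any knowledge of its fusion rules. Concavity replaces the infinitely many weights of $H_\Lambda$ by the extremal ones, much as it isolates the smallest q-dimensions in [8,10]. The critical level 2 is the number $(\theta|\theta)$, which enters through eq. (6a).

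We have not considered the further splitting of the spaces $H_{\Lambda,\lambda}$ into irreducible modules of the coset chiral algebra. This is the problem of fixed point resolution [19,9]. Theorem 1 shows that for $k\ge3$, the only vacuum pairs such a resolution must take into account are those given by the centre.
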